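\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newcommand{\CC}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ric}{Ric}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[The complex Monge-Amp\`ere obstacle problem]{Optimal regularity and free
boundaries in the complex Monge-Amp\`ere obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study nonnegative plurisubharmonic solutions of
$\det(u_{i\bar j})=f\chi_{\{u>0\}}$ with smooth positive data in a strictly
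pseudoconvex domain in $\CC^n$, $n\ge2$. We prove that the solution is of class
$\mathcal C^{1,1/n}$, which is optimal. The free boundary has finite
$(2n-1)$-dimensional Hausdorff measure and contains no analytic discs. Outside
a compact set of zero $(2n-1)$-dimensional measure it is a smooth strictly
pseudoconvex hypersurface, and the regular points are characterized by the
growth of the solution. No convexity is assumed.
\end{abstract}
\maketitle

\section{Introduction}

Two theorems of Caffarelli describe the free boundary of a nonnegative solution
of $\Delta u=f\chi_{\{u>0\}}$ with smooth $f>0$. It is regular near every point
at which the zero set has positive density \cite{Caf77}, and its Hausdorff
measure of codimension one is locally finite \cite{Caf81}.

In several complex variables the role of the Laplacian is taken by the complex
Monge-Amp\`ere operator. By a theorem of Harvey and Wells \cite{HW73} the
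minimum set of a smooth strictly plurisubharmonic function lies locally in a
totally real submanifold. S.~Dinew and \.Z.~Dinew \cite{DD16} examined what
survives when one only knows that the Monge-Amp\`ere density is positive, and
they pointed to two problems in dimension $n\ge2$. The first was whether
$\mathcal C^{1,\alpha}$ solutions with $\alpha>1-2/n$ are classical. It has
recently been settled by Deng, Hu, Huang, Liu, Sheng and Zhang \cite{DH+26};
see also \cite{CHS26,HLT26} for related interior estimates. The second was the
free boundary problem for the complex Monge-Amp\`ere equation. The interior
estimates just quoted do not reach the free boundary, where the density jumps
to zero, and we know of no earlier regularity theory for this problem. Our aim
is to provide one.

Throughout, $\Omega\Subset\CC^n$, $n\geq2$, is a smooth strictly pseudoconvex
domain, and $f\in\mathcal C^\infty(\overline\Omega)$ and
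$\varphi\in\mathcal C^\infty(\pa\Omega)$ are strictly positive. We look for a
plurisubharmonic $u\in\mathcal C(\overline\Omega)$ such that
\begin{equation}\label{P}
u\ge0,\qquad \det(u_{i\bar j})=f\chi_{\{u>0\}}\ \text{ in }\Omega,
\qquad u=\varphi\ \text{ on }\pa\Omega,
\end{equation}
the equation being understood as in \cite{BT76}. We write
$$K=u^{-1}(0),\qquad M=\Omega\setminus K,\qquad \Gamma=\pa K,\qquad
\gamma=1+\tfrac1n,\qquad w=(\gamma u)^{1/\gamma}.$$

The real analogue of \eqref{P} is well understood. Suppose that the zero set
has positive measure. Savin \cite{Sa05} proved that for $f\equiv1$ the free
boundary is uniformly convex and $\mathcal C^{1,1}$. Smoothness was obtained by
G\'alvez, Jim\'enez and Mira \cite{GJM15} in the plane and by Huang, Tang and
Wang \cite{HTW24} in all dimensions; see \cite{JTX25,JM+26} for further
developments. That theory rests on the convexity of the zero set and on the
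Legendre transform. Neither is available in the complex case, where $K$ need
not even be connected. Nevertheless the solution has the regularity suggested
by the real case:

\begin{theorem}\label{A}
Problem \eqref{P} has a unique solution $u$. It belongs to
$\mathcal C^{1,1/n}(\overline\Omega)\cap\mathcal C^\infty(M)$, the function $w$
is Lipschitz, and for some $c>0$
\begin{equation}\label{levi}
(u_{i\bar j})\ge c\,|\nabla u|\,I\qquad\text{in }M.
\end{equation}
\end{theorem}

Call $x\in\Gamma$ {\it regular} if near $x$ one has $w=W_+=\max(W,0)$ for a
smooth function $W$ with $dW(x)\neq0$. Near such a point $\Gamma$ is a smooth
hypersurface and $u$ is comparable to $\operatorname{dist}(\cdot,K)^{1+1/n}$.
Put
$$\Sigma=\{x\in\Gamma\ |\ \nabla w(z)\to0\text{ as }M\ni z\to x\}.$$
Our main result is the following:

\begin{theorem}\label{B}
Let $u$ solve \eqref{P}. Then
\begin{enumerate}
\item Every point of $\Gamma\setminus\Sigma$ is regular. At these points $K$ is
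strictly pseudoconvex, with a uniform lower bound for the Levi form.
\item The set $\Sigma$ is compact, $\HH^{2n-1}(\Sigma)=0$ and
$\HH^{2n-1}(\Gamma)<\infty$.
\item $\Gamma$ contains no nonconstant analytic disc.
\end{enumerate}
\end{theorem}

Thus at each $x\in\Gamma$ either the free boundary is regular, or
$u(z)=o(|z-x|^{1+1/n})$. The exponent in Theorem \ref{A} is optimal for
{\it every} solution whose zero set has an interior point (Corollary
\ref{gap}). The set $\Sigma$ may have dimension $n$, and both theorems fail
for general local solutions (Examples \ref{torus} and \ref{local}).

One ingredient is a local statement which may be of independent interest. Let
$z=(z',z_n)$, $x_n=\re z_n$ and
$$\rho=x_n+|z'|^2,\qquad f_0=\tfrac1{4n},\qquad D_r=\{|z'|<r,\ |z_n|<r^2\}.$$

\begin{theorem}\label{C}
There is $\ep_*=\ep_*(n)>0$ with the following property. Let
$f\in\mathcal C^\infty(\overline{D_1})$, and let $u\in\mathcal C^1(D_1)$ be
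nonnegative and plurisubharmonic. Assume that on $\{u>0\}$ it is smooth and
satisfies $\det(u_{i\bar j})=f$. If
$$\|u-\rho_+^\gamma/\gamma\|_{L^\infty(D_1)}+\|f-f_0\|_{\mathcal C^3(D_1)}
\le\ep_*,$$
then all free boundary points in $D_{1/16}$ are regular. On
$D_{1/16}\cap\{u>0\}$ one has $\pa w/\pa x_n\ge1/2$ and
$|D^lw|\le C(n,l,\|f\|_{\mathcal C^{6l}})$ for all $l\geq1$.
\end{theorem}

The main new observation is that
$|u_{z_n}|^k\,|dz_1\wedge\dots\wedge dz_k|^2$, with the norm taken in the
K\"ahler metric $(u_{i\bar j})$, obeys a maximum principle for
$1\le k\le n-1$ (Lemma \ref{key}). The case $k=1$ yields \eqref{levi}, whose
real counterpart Savin obtained from Pogorelov's estimate for the Legendre
transform. Equality in the case $k=n-1$ identifies the blow-ups, and thereby
replaces the convexity of blow-ups in Caffarelli's theory.

Several other ideas are borrowed. The computations in the K\"ahler metric
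follow the methods of \cite{CY75,Ya78}. Lemma \ref{modica} and its use are
modelled on Modica's gradient bound \cite{Mo85} and the associated monotonicity
formula. Blowing up along a sequence which realizes an upper limit is a device
from \cite{AC81}, and improvement of flatness by compactness follows the scheme
of \cite{Sa07,DS11}. The model $\rho_+^\gamma$ is an instance of the Calabi
ansatz; for $n=2$ it is the model of Hitchin's folded hyperk\"ahler metrics
(see \cite{Bi19}).

\section{Preliminaries}

{\bf The K\"ahler metric.} To a smooth strictly plurisubharmonic function $v$
we attach
$$g=(v_{i\bar j}),\qquad L=g^{i\bar j}\pa_i\pa_{\bar j},\qquad
T=L|z|^2=\sum g^{i\bar i},\qquad S=|\pa v|_g^2 .$$
Then $Lv=n$, $g\ge I/T$ and $\Ric_{i\bar j}=-(\log\det g)_{i\bar j}$. Moreover
\begin{equation}\label{basic}
|\bar\pa v_i|_g^2=v_{i\bar i},\qquad |v_i|^2\le S\,v_{i\bar i}.
\end{equation}
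The symbols $\nabla$, $\Delta$ and norms without a subscript are Euclidean, and
$v_e$ is the derivative in a real unit direction $e$.

\medskip
{\bf Elliptic regularity.} Besides the linear theory of \cite{GT} we use three
known results.

\begin{theorem}\label{known}
Let $B'\Subset B$ be balls in $\CC^n$. All the functions below are smooth.
\begin{enumerate}
\item[(a)] {\rm(\cite{ART15})} If $|v|+|\nabla v|^{n-1}|\Delta v|\le A$ in $B$,
then $\|v\|_{\mathcal C^{1,1/n}(B')}\le C(A,B,B')$.
\item[(b)] {\rm(Evans-Krylov, see \cite{Wa12}, and Schauder)} If $|v|\le A$ and
$A^{-1}I\le(v_{i\bar j})\le AI$ in $B$, then each derivative of $v$ is bounded
on $B'$ in terms of $A,B,B'$ and finitely many derivatives of
$\det(v_{i\bar j})$.
\item[(c)] {\rm(\cite{Sa07})} Let $V$ be strictly plurisubharmonic near
$\overline B$. If plurisubharmonic functions $v^m$ converge to $V$ uniformly
and $\det(v^m_{i\bar j})\to\det(V_{i\bar j})$ in $\mathcal C^3(\overline B)$,
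then $v^m\to V$ in $\mathcal C^{2,1/2}(B')$.
\end{enumerate}
\end{theorem}

To get (c) in this form, use the implicit function theorem to find
$V^m\to V$ in $\mathcal C^{4,1/2}$ with the same densities as $v^m$, and apply
Savin's small perturbation theorem to $v^m-V^m$.

\medskip
{\bf The model solution.} For a smooth function $W$ put
$U_W=W_+^\gamma/\gamma$, so that $u=U_w$. On $\{W>0\}$
\begin{equation}\label{E}
\begin{gathered}
(U_W)_{i\bar j}=W^{1/n}\Big(W_{i\bar j}+\frac{W_iW_{\bar j}}{nW}\Big),\\
\det\big((U_W)_{i\bar j}\big)=E[W]:=W\det(W_{i\bar j})
+\frac1n\sum \operatorname{cof}(W_{k\bar l})^{i\bar j}W_iW_{\bar j}.
\end{gathered}
\end{equation}
The expression $E[W]$ makes sense for either sign of $W$, and $E[\rho]=f_0$.
We shall use the maps
$$\lambda_r(z)=(rz',r^2z_n),\quad \sigma_\xi(z)=(z',z_n+\xi\cdot z'),\quad
H_x(z)=x+(z',z_n-2\overline{x'}\cdot z').$$
They satisfy $\rho\circ\lambda_r=r^2\rho$ and $\rho\circ H_x=\rho+\rho(x)$. If
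$u$ has density $f$, then $r^{-2\gamma}u\circ\lambda_r$ has density
$f\circ\lambda_r$. The maps $\sigma_\xi$ and $H_x$ have Jacobian one.

Let $L_0$ be the operator $L$ of $U_\rho$ on $\{\rho>0\}$. Use the coordinates
$(z',y,\rho)$, where $y=\im z_n$, and put $Z_a=\pa_a+i\bar z_a\pa_y$ and
$\Delta_H=\frac12\sum_{a<n}(Z_a\bar Z_a+\bar Z_aZ_a)$. A computation gives
$L_0=\rho^{-1/n}\big(\Delta_H+(n-1)\pa_\rho+n\rho(\pa_\rho^2+\pa_y^2)\big)$.
Hence the linearization of $E$ at $\rho$ is $f_0\mathcal L$, where
\begin{equation}\label{lin}
\mathcal Lh:=L_0(\rho^{1/n}h)=\Delta_Hh+(n+1)h_\rho+n\rho(h_{\rho\rho}+h_{yy}).
\end{equation}

Give $z',\bar z'$ weight one and $z_n,\bar z_n$ weight two. Let $\mathcal P_k$
be the space of real polynomials whose monomials have weights between $2$ and
$k$. The norm $\|\cdot\|$ of a polynomial is the sum of the moduli of its
coefficients. The operator $\mathcal L$ lowers weights by exactly two. For
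$p=p(z',y)$ we have $\mathcal L(\rho^{j+1}p)=(j+1)(n+1+nj)\rho^jp$ modulo
$\rho^{j+1}$. By descending induction on $j$, $\mathcal L$ maps $\mathcal P_k$
{\it onto} the real polynomials of weighted degree at most $k-2$.

\section{Optimal regularity of the solution}

We begin with the maximum principle mentioned in the introduction.

\begin{lemma}\label{key}
Let $v$ be smooth and strictly plurisubharmonic, with $\log\det g=G(z)+F(v)$
and $F''\le0$. Let $1\le k\le n-1$ and $N=\det(g^{a\bar b})_{a,b\le k}$. Near a
point where $v_n\ne0$ write $\log v_n=\ell+i\vartheta$ and $q=\log N+k\ell$. If
$e_{k+1},\dots,e_n$ is a $g$-unitary basis of the span of
$\pa_{k+1},\dots,\pa_n$, then
\begin{equation}\label{keyineq}
Lq\ge\sum_{j>k}\Big(\frac1k|e_jq|^2-2\re(e_jq\ \bar e_j\ell)
+k|e_j\vartheta|^2\Big)-C_G\Big(T+\frac1{|v_n|}\Big),
\end{equation}
where $C_G=C(n)\|\nabla G\|_{\mathcal C^1}$. Moreover $L\log T\ge-F'-C_GT$
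everywhere.
\end{lemma}

\begin{proof}
Complete the basis to a unitary one, $e_1,\dots,e_n$, and take holomorphic
normal coordinates for $g$ adapted to it. Let $h^1,\dots,h^k$ be linear
combinations of $z_1,\dots,z_k$ with $dh^a(e_j)=\delta_{aj}$ at the point. Up
to a constant factor, $N$ is the Gram determinant of the forms $dh^a$.
Differentiating it in the normal coordinates we get
$$e_j\log N=\sum_{a\le k}h^a_{aj},\qquad
L\log N=\sum_{a\le k}\Ric(e_a,\bar e_a)
+\sum_{a\le k}\sum_{j>k}\sum_{i}|h^a_{ij}|^2 .$$
Now $\Ric=-\pa\bar\pa G-F'g-F''\pa v\otimes\bar\pa v$ and $F''\le0$. Keeping
only the terms with $i=a$ we obtain
\begin{equation}\label{logN}
L\log N\ge-kF'-C_GT+\frac1k\sum_{j>k}|e_j\log N|^2 .
\end{equation}
In particular $L\log g^{i\bar i}\ge-F'-C_GT$ for each $i$. The convexity of
$\log\sum e^{t_i}$ gives the same bound for $L\log T$.

Differentiating the equation we get $Lv_n=F'v_n+G_n$. The crucial point is that
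$\bar e_jv_n=g(\pa_n,\bar e_j)$ vanishes for $j\le k$. Therefore
$$L\ell=F'+\re\frac{G_n}{v_n}-\re\sum_{j>k}\frac{e_jv_n\ \bar e_jv_n}{v_n^2}
=F'+\re\frac{G_n}{v_n}-\sum_{j>k}\big(|e_j\ell|^2-|e_j\vartheta|^2\big).$$
Multiply this by $k$, add it to \eqref{logN} and substitute
$e_j\log N=e_jq-k\,e_j\ell$. The terms with $F'$ and with $|e_j\ell|^2$ cancel,
and \eqref{keyineq} remains.
\end{proof}

{\bf Penalization.} Fix a smooth concave function $\beta$ on $[0,\infty)$ with
$\beta(t)=t$ for $t\le1/2$ and $\beta(t)=1$ for $t\ge2$. For small $\ep>0$ and
$t>0$ let
$$b(t)=\beta(t/\ep)^n,\qquad F=\log b,\qquad m(t)=\frac1{b(t)}\int_0^tb,\qquad
G=\log f .$$
Then $0\le F'\le n/t$, $-C/t^2\le F''\le0$, $m\le t$ and $m'=1-F'm$. Bounding
$\beta$ by its tangent line gives $F'm\le n/(n+1)$. So $1/(n+1)\le m'\le1$.

Consider the problem
$$\det(v_{i\bar j})=f\,b(v)\ \text{ in }\Omega,\qquad
v=\varphi\ \text{ on }\pa\Omega .$$
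Let $\varrho$ be a strictly plurisubharmonic defining function of $\Omega$, and
extend $\varphi$ to a smooth positive function on $\overline\Omega$. Since
$b(t)\le(t/\ep)^n$, the function $\varphi e^{A\varrho}$ is a positive
subsolution for large $A=A(\ep)$. Modify $b$ below the minimum of this
subsolution so that it is positive and nondecreasing on $\mathbb R$. Then
\cite{CKNS85} and the comparison principle give a strictly plurisubharmonic
solution $v\in\mathcal C^\infty(\overline\Omega)$ with
$v\ge\varphi e^{A\varrho}>0$.

From now on constants do not depend on $\ep$. Since $b\le1$, $v$ lies between a
fixed function $\varphi+C\varrho$ and the harmonic extension of the boundary
data. Hence $v\le C$ in $\Omega$, $|\nabla v|\le C$ on $\pa\Omega$, and
$b(v)=1$ in a fixed neighborhood of $\pa\Omega$. We have $Lv_e=F'v_e+G_e$ and
$T\ge c$. So for large $A$ the function $v_e+A|z|^2$ has no interior maximum at
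which $v_e\geq0$, and thus $|\nabla v|\le C$ in $\Omega$. The boundary second
order estimates of \cite{CKNS85} (see also \cite{Gu98}) use only this bound and
the equation near $\pa\Omega$. They give $C^{-1}I\le g\le CI$ on $\pa\Omega$.

\begin{proposition}\label{apriori}
In $\Omega$ we have
$${\rm(i)}\ \ |\nabla v|\,T\le C,\qquad {\rm(ii)}\ \ S\le Cv,\qquad
{\rm(iii)}\ \ b(v)\,v^{2/3}\,T\le C.$$
\end{proposition}

\begin{proof}
Let $\chi=A|z|^2$ with $A$ large. The test functions below are bounded from
above on $\pa\Omega$, so only interior maxima need to be considered.

(i) Take $k=1$ in Lemma \ref{key} and consider a maximum of $q+\chi$. There
$e_jq=-e_j\chi$. Since $\bar e_j\ell=\bar e_jv_n/v_n-i\bar e_j\vartheta$ and
$\pa_n=\sum_{j>1}(\bar e_jv_n)e_j$, the sum in \eqref{keyineq} equals
$$\sum_{j>1}|e_j\chi+ie_j\vartheta|^2+2\re\frac{\chi_n}{v_n}.$$
Thus $0\ge(A-C)T-CA/|v_n|$, and $|v_n|g^{1\bar1}\le|v_n|T\le C$ at the maximum.
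Consequently $|v_n|g^{1\bar1}\le C$ in $\Omega$, in every unitary system of
coordinates. At a given point choose a system in which $|v_1|=\dots=|v_n|$, and
apply this bound to all its permutations.

(ii) At a point where $S>0$ take normal coordinates for $g$ with
$\pa v=(\sqrt S,0,\dots,0)$. Then $S_j=\sqrt S(v_{1j}+\delta_{1j})$ and
$LS=\sum|v_{ij}|^2+n+S\Ric_{1\bar1}$, so that
$$L\log S\ge\frac{n+1-2\re\langle\pa\log S,\pa v\rangle_g}S-F'-F''S-CT .$$
Let $\psi$ be a positive function. At a maximum of $\log S-\log\psi(v)+\chi$ we
get, for any $A\ge0$,
\begin{equation}\label{Smax}
0\ge\frac{n+1}S-(n+2)\frac{\psi'}\psi-F'-(F+\log\psi)''S+(A-C)T-CA\sqrt{T/S}.
\end{equation}
Take $\psi=m$ and $A$ large. As $(F+\log m)''=-m'/m^2$ and $F'\leq 1/m$, we
obtain $S/m\le C+Cm/S$ at the maximum. Hence $S\le Cm(v)\le Cv$ in $\Omega$.

(iii) Let $\Lambda=b(v)v^{2/3}T$ and $\kappa=v^{-4/3}|\nabla v|^2$. Consider a
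maximum of $\log\Lambda+\chi+\min(\kappa,1)$, and suppose that $\Lambda$ is
large there. By (i), $\kappa\le C\Lambda^{-2}<1$ nearby. Lemma \ref{key} and
(ii) give $L(\log\Lambda+\chi)\ge-C/v$. Let $P=\sum_e|\pa v_e|_g^2$, where $e$
runs over a real orthonormal basis. Using (ii) and $|\nabla v|^2\le Cv$ we find
$$L\kappa\ge v^{-4/3}\big(2P-C-C|\nabla v|\sqrt{P/v}-C|\nabla v|^2/v\big)
\ge v^{-4/3}(P-C).$$
So $P\le C$ at the maximum. On the other hand \eqref{basic} gives
$P\ge c\Delta v\ge c(T\det g)^{1/(n-1)}\ge c\Lambda^{1/(n-1)}$. This bounds
$\Lambda$.
\end{proof}

By (i) all eigenvalues of $g$ are at least $c|\nabla v|$. Their product is
bounded, so
$$0\le|\nabla v|^{n-1}\Delta v\le C .$$
Near $\pa\Omega$ the Laplacian $\Delta v$ is bounded, by (iii). Theorem
\ref{known}(a) and the boundary $W^{2,p}$ estimates now bound $v$ in
$\mathcal C^{1,1/n}(\overline\Omega)$. Let $u\geq0$ be a $\mathcal C^1$ limit
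along a sequence $\ep\to0$, and define $K,M,\Gamma,w$ for this function. By
(iii) and Theorem \ref{known}(b) the convergence is smooth in $M$. There
$\det(u_{i\bar j})=f$ and, with $g,L,S,T$ now referring to $u$,
\begin{equation}\label{est}
|\nabla u|\,T\le C,\qquad S\le Cu,\qquad T\le Cu^{-2/3}.
\end{equation}
Inequality \eqref{levi} holds in $M$, and also in all of $\Omega$ in the sense
of currents. By \eqref{basic},
$|\nabla u|^{n+1}\le CS|\nabla u|^{n-1}\Delta u\le Cu$. Since
$\nabla u=w^{1/n}\nabla w$, the function $w$ is Lipschitz.

\begin{proof}[End of the proof of Theorem \ref{A}]
By \cite{BT76} the Monge-Amp\`ere measure of $u$ is the weak limit of
$fb(v)\,dV$, so it is absolutely continuous. Its density is $f$ on $M$ and $0$
in the interior of $K$. Proposition \ref{measure} below, which uses only the
properties of $u$ listed above, shows that $\Gamma$ is Lebesgue null. Hence $u$
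solves \eqref{P}. If $u^1,u^2$ are two solutions, then on $\{u^1>u^2\}$ the
density of $u^1$ is $f$ and that of $u^2$ is at most $f$. By the comparison
principle this set is empty.
\end{proof}

\section{The size of the free boundary}

Assume that $K\neq\emptyset$ and fix $0<t_0<\frac14\min\varphi$. For the model
solution $S=(n+1)u$. We need \eqref{est} with this sharp constant.

\begin{lemma}\label{modica}
On $\{0<u\le t_0\}$ we have $S\le(n+1)u+Cu^{4/3}$.
\end{lemma}

\begin{proof}
Fix $\nu>0$ and let
$$k(t)=\mu t^{1/3}+\nu t^{-1/3},\qquad a=n+1+k,\qquad \psi(t)=t\,a(t).$$
Choose $\mu_0>0$, independent of $\nu$, so that $S<\psi(u)$ on $\{u=t_0\}$
whenever $\mu\ge\mu_0$. By \eqref{est} the same strict inequality holds where
$u$ is small, and $S\le\psi(u)$ on $\{0<u\le t_0\}$ for large $\mu$. Take the
least such $\mu\ge\mu_0$. If $\mu>\mu_0$, then $S=\psi(u)$ at an interior
point. With $t=u$, inequality \eqref{Smax} for $A=0$, $F=0$ gives there
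$$(\psi'-1)(\psi'-n-1)-\psi\psi''\le CT\psi\le Ct^{1/3}a .$$
Put $j=tk'$. Then $|j|\le k/3$, $\psi'=a+j$ and $t\psi''=j+k/9$. Since $a\ge3$,
the left hand side equals
$$k(a-1)+j(k-1)+j^2-\tfrac19ak\ \ge\ k\big(\tfrac59a-1\big)\ \ge\
\tfrac29\mu t^{1/3}a .$$
So $\mu\le C$ independently of $\nu$. Now let $\nu\to0$.
\end{proof}

\begin{lemma}\label{volume}
The volume of $\{0<w<s\}$ is at most $Cs$.
\end{lemma}

\begin{proof}
The cofactor matrix $fg^{i\bar j}$ is divergence free. Hence
$\int_M(n\eta(u)+\eta'(u)S)f\,dV=0$ for Lipschitz functions $\eta$ with compact
support in $(0,t_0)$. Take $\eta(u)=(t-u)_+\min(1,(u/\delta-1)_+)$ and let
$\delta\to0$. Since $S\le Cu$, the layer $\{\delta<u<2\delta\}$ does not
contribute in the limit. For $J(t)=\int_M(t-u)_+f\,dV$ and almost every $t<t_0$
Lemma \ref{modica} gives
$$nJ(t)=\int_{\{0<u<t\}}Sf\,dV\le(n+1+Ct^{1/3})\big(tJ'(t)-J(t)\big).$$
Thus $(\log J)'\ge(1+1/\gamma)/t-Ct^{-2/3}$. Integrating from $t$ to $t_0$ we
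get $J(t)\le Ct^{1+1/\gamma}$. The volume of $\{0<u<t\}$ is at most
$CJ(2t)/t\le Ct^{1/\gamma}$.
\end{proof}

In $M$ we have $\sum u_{i\bar i}\ge nf^{1/n}$. The maximum principle for
$u-c|z-x|^2$ on $M\cap B(x,r)$ gives the usual nondegeneracy estimate
\begin{equation}\label{nondeg}
\sup_{B(x,r)}u\ge(\min f)^{1/n}r^2\qquad\text{if }x\in\overline M,\
B(x,r)\subset\Omega .
\end{equation}
This does not match the upper bound $Cr^\gamma$, so porosity cannot be deduced
as in the linear case. Averaging over many scales serves as a substitute.

\begin{proposition}\label{measure}
Let $X\subset\Gamma$ be compact and let $X_r$ be its $r$-neighborhood. Then
$$\HH^{2n-1}(X)\le C\limsup_{r\to0}\ r^{-1}\sup_{X_r}w .$$
In particular $\HH^{2n-1}(\Gamma)<\infty$.
\end{proposition}

\begin{proof}
Let $r_k=2^{-k}$, and for $x\in\Gamma$ let $\theta_k(x)$ be the proportion of
$B(x,r_k)$ occupied by $M$. As $u$ is subharmonic,
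$\sup_{B(x,r_{k+1})}u\le4^n\theta_k(x)\sup_{B(x,r_k)}u$. Multiply these
inequalities for $N<k\le2N$ and use \eqref{nondeg}. This gives
$\prod 4^n\theta_k(x)\ge c\,16^{-N}$, whence
$$\frac1N\sum_{N<k\le2N}\theta_k(x)\ge c\qquad\text{for all }x\in\Gamma
\text{ and large }N.$$
Let $\mu$ be a measure on $X$ such that, for some $\delta>0$,
$\mu(B(z,r))\le r^{2n-1}$ for all $z$ and all $r<\delta$. By Fubini's theorem
and Lemma \ref{volume},
$$\int\theta_k\,d\mu\le Cr_k^{-1}\operatorname{vol}(M\cap X_{r_k})
\le Cr_k^{-1}\sup_{X_{r_k}}w$$
for large $k$. Averaging over $k$ we see that $\mu(X)$ obeys the asserted
bound, with a constant independent of $\delta$. By Frostman's lemma
\cite[Chapter 8]{Ma95} the supremum of such masses $\mu(X)$ is at least
$c(n)\HH^{2n-1}(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(3)]
Suppose that $\alpha$ is a nonconstant analytic disc in $\Gamma$. Passing to a
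smaller disc we may assume that $|\alpha'|\ge c$. Let
$I(\zeta,r)=\int u(\alpha(\zeta)+r\xi)\,\omega(\xi)\,dV(\xi)$, where $\omega$
is a standard mollifier. By \eqref{levi},
$$\Delta_\zeta I\ge c\int|\nabla u|(\alpha(\zeta)+r\xi)\,\omega(\xi)\,dV(\xi)
\ge c\,\pa_rI .$$
Since $I(\cdot,0)=0$, every test function $\eta\ge0$ on the disc satisfies
$\int\eta I(\cdot,r)\le C\int_0^r\int|\Delta\eta|\,I(\cdot,s)\,ds$. By
induction $I(\cdot,r)=O(r^N)$ in $L^1_{loc}$ for every $N$. But \eqref{nondeg}
and subharmonicity give $I\ge cr^2$, a contradiction.
\end{proof}

\section{Flat free boundaries}

In this section we prove Theorem \ref{C}. A {\it local solution} is a function
$u$ on $D_1$ as in that theorem, without the smallness assumption. Constants
depend only on $n$ and on the integer $k$ below, unless stated otherwise.

\begin{lemma}\label{trap}
There are $\ep_0,C>0$ with the following property. Let $u$ be a local solution,
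let $\|W-\rho\|_{\mathcal C^2(D_1)}\le\ep_0$, and suppose that
$|u-U_W|\le\ep$ and $|E[W]-f|\le\ep$ in $D_1$, where $\ep\le\ep_0$. Then
$$U_{W-C\ep}\le u\le U_{W+C\ep}\qquad\text{in }D_{1/2}.$$
\end{lemma}

\begin{proof}
We first choose $B$ large and then $\ep_0$ small. For $|s|\le1$ the function
$U_{W+s}$ is strictly plurisubharmonic where it is positive. Also
$((e^{W+s})_{i\bar j})\ge c_0I$, and $|E[W+s]-f|\le\ep+C\ep_0|s|$ by \eqref{E}.
Put
$$s=4ne^4B\ep,\qquad
\Phi_\pm(t)=\int_0^{t_+}\big(\tau^{1/n}\pm B\ep e^\tau\big)_+\,d\tau .$$
Since $(\tau+s)^{1/n}-\tau^{1/n}\ge s/(4n)$ on $[0,3]$, we have
$\Phi_+(W-s)\le U_W\le\Phi_-(W+s)$. Fix $p\in D_{1/2}$ and let
$\chi=16\ep|z-p|^2$, so that $\chi\ge\ep$ on $\pa D_{3/4}$. We claim that
$$\Phi_+(W-s)-\chi\le u\le\Phi_-(W+s)+\chi\qquad\text{in }D_{3/4}.$$
Evaluated at $p$, this proves the lemma. Both inequalities hold on
$\pa D_{3/4}$.

Suppose that $u-\Phi_-(W+s)-\chi$ has a positive maximum at $z$. Then $u(z)>0$.
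Let $t_*$ be the unique zero of $\tau^{1/n}-B\ep e^\tau$ in $[0,4]$. If
$W(z)+s<t_*$, then $(u_{i\bar j})\le16\ep I$ at $z$, which is impossible.
Otherwise $U_{W+s}-B\ep e^{W+s}+\text{const}$ touches $\Phi_-(W+s)$ from above
at $z$. Hence $(u_{i\bar j})+(c_0B-16)\ep I\le((U_{W+s})_{i\bar j})$ there, and
$$f^{1/n}+(c_0B-16)\ep\le E[W+s]^{1/n}\le f^{1/n}+C(1+B\ep_0)\ep .$$
This is false by the choice of $B$ and $\ep_0$.

Suppose that $\Phi_+(W-s)-\chi-u$ has a positive maximum at $z$. Then $W(z)>s$
and $|\nabla u(z)|\ge(B/2-C)\ep>0$, so $u(z)>0$. At $z$ we have
$(u_{i\bar j})\ge((U_{W-s})_{i\bar j})+(c_0B-16)\ep I$, which is contradictory
in the same way.
\end{proof}

Write $D_r^+=D_r\cap\{\rho>0\}$.

\begin{lemma}\label{linear}
Let $L_0\psi=0$ and $|\psi|\le1$ in $D^+_{1/2}$, and let $\psi$ vanish
continuously on $\{\rho=0\}$. Then each derivative of $h=\rho^{-1/n}\psi$ is
bounded in $D_{1/8}^+$ by a constant independent of $\psi$.
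\end{lemma}

\begin{proof}
Let $r<1/2$ and $p\in D_r^+$. The function $e^\rho$ is strictly
plurisubharmonic and $L_0\rho^{1/n}=0$. So for suitable constants
$A|z-p|^2+B(C\rho^{1/n}+1-e^\rho)$ is a supersolution which dominates $|\psi|$
on $\pa D_{1/2}^+$. Thus $|\psi|\le C_r\rho^{1/n}$ in $D_r^+$.

The maps $\lambda_t$ and $H_x$ with $\rho(x)=0$ preserve the equation and act
transitively on $\{\rho>0\}$. Interior estimates therefore give
$|\nabla\psi|\le C_r\rho^{1/n-1}$, so $\psi$ is $1/n$-H\"older continuous up to
$\{\rho=0\}$. The same estimates apply, in smaller boxes, to difference
quotients of $\psi$ along one-parameter groups of maps $H_x$. These groups are
generated by the fields $Y=\pa_y$ and
$Y=\pa_\xi-2\im(\bar\xi\cdot z')\pa_y$, where $\pa_\xi$ is the real derivative
in the direction $\xi\in\CC^{n-1}$. The usual iteration of H\"older difference
quotients \cite[Lemma 5.6]{CC95} shows that $Y\psi$ is again a bounded solution
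vanishing on $\{\rho=0\}$. By induction, all derivatives of $h$ in the
variables $(z',y)$ are bounded in $D^+_{1/4}$.

By \eqref{lin}, $n(\rho^\gamma h_\rho)_\rho=\rho^{1/n}R$ with
$R=-\Delta_Hh-n\rho h_{yy}$. Since $h$ is bounded, the constant of integration
vanishes and
$$h_\rho(z',y,\rho)=\frac1n\int_0^1t^{1/n}R(z',y,t\rho)\,dt .$$
Induction on the number of $\rho$-derivatives finishes the proof.
\end{proof}

\begin{definition}
Fix $k\ge3$. A triple $(u,f,W)$ is $(\ep,\delta)$-flat if $u$ is a local
solution with density $f$, the origin is a free boundary point,
$W\in\mathcal P_k$ and
$$\|u-U_W\|_{L^\infty(D_1)}\le\ep,\qquad
\|E[W]-f\|_{\mathcal C^k(D_1)}\le\delta\ep .$$
\end{definition}

\begin{lemma}\label{step}
For every $k\ge3$ there are $r,\delta\in(0,1/16)$ and $C$ such that the
following holds. Let $(u,f,W)$ be $(\ep,\delta)$-flat with $\ep\le\delta^2$ and
$\|W-\rho\|\le\delta^2$. Then there are $\xi\in\CC^{n-1}$ and
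$W'\in\mathcal P_k$ with $|\xi|+\|W'-W\|\le C\ep$, such that
$$\big(r^{-2\gamma}u\circ\sigma_\xi\circ\lambda_r,\ \
f\circ\sigma_\xi\circ\lambda_r,\ \ r^{-2}W'\circ\lambda_r\big)$$
is $(r^{k-3/2}\ep,\delta)$-flat.
\end{lemma}

\begin{proof}
Consider triples $(u_j,f_j,W_j)$ satisfying the assumptions with parameters
$\ep_j$ and $\delta_j\to0$. It suffices to obtain the conclusion along a
subsequence, with $r$ and $C$ depending only on $n$ and $k$.

Let $\psi_j=(u_j-U_{W_j})/\ep_j$. By Lemma \ref{trap},
$|\psi_j|\le C(W_j+C\ep_j)_+^{1/n}$ in $D_{1/2}$. By Theorem \ref{known}(c),
$u_j\to U_\rho$ in $\mathcal C^2_{loc}(D_1^+)$. So on compact subsets of
$D_1^+$ the $\psi_j$ solve linear equations whose coefficients tend to those of
$f_0L_0$ and whose right hand sides are $O(\delta_j)$. By the Krylov-Safonov
estimate and Lemma \ref{linear}, a subsequence converges uniformly in $D_{1/2}$
to $\rho_+^{1/n}h$. Here $\mathcal Lh=0$, and the derivatives of $h$ are
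universally bounded in $D^+_{1/8}$.

Let $P$ be the Taylor polynomial of $h$ at $0$ of weighted degree $k$. Then
$\|P\|\le C$ and $\mathcal LP=0$. For each fixed $r<1/16$ and large $j$ we
obtain
\begin{equation}\label{improved}
\begin{gathered}
|u_j-U_{W_j+\ep_jP}|\le Cr^{2\gamma+k-1}\ep_j\quad\text{in }D_{2r},\\
\|E[W_j+\ep_jP]-E[W_j]\|\le C\delta_j^2\ep_j .
\end{gathered}
\end{equation}
Rescale by $\lambda_r$ and apply Lemma \ref{trap} at the origin, which is a
free boundary point. This gives $|P(0)|\le Cr^{k+1}$ for all small $r$. Hence
$P(0)=0$.

Choose $R_j\in\mathcal P_k$ with $\|R_j\|\le C\delta_j\ep_j$ so that
$f_0\mathcal LR_j$ is the Taylor polynomial of $f_j-E[W_j]$ of weighted degree
$k-2$. Let $W''=W_j+\ep_jP+R_j$. For large $j$ the first estimate in
\eqref{improved} holds with $W''$ in place of $W_j+\ep_jP$, and
$$\|(E[W'']-f_j)\circ\lambda_{2r}\|_{\mathcal C^k(D_1)}
\le C(r^{k-1}+\delta_j)\,\delta_j\ep_j .$$
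There is $\xi=O(\ep_j)$ such that $W'=W''\circ\sigma_\xi$ has no terms of
weight one, and then $W'\in\mathcal P_k$. Since
$\sigma_\xi\circ\lambda_r=\lambda_r\circ\sigma_{\xi/r}$ and $\xi/r\to0$, the
new triple is $(Cr^{k-1}\ep_j,\delta_j)$-flat for large $j$. It remains to fix
$r$ with $Cr^{1/2}\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
{\it Step 1: iteration.} Let $(u,f,\rho)$ be $(\ep,\delta)$-flat, with $\delta$
as in Lemma \ref{step} and $\ep$ small depending on $k$. The map
$W\mapsto r^{-2}W\circ\lambda_r$ fixes $\rho$ and does not increase norms in
$\mathcal P_k$. So the lemma can be applied indefinitely. We obtain
$(\ep_j,\delta)$-flat triples
$$(r^{-2\gamma j}u\circ\Lambda_j,\ f\circ\Lambda_j,\ W_j),\qquad
\Lambda_j=\sigma_{\xi_j}\circ\lambda_{r^j},\qquad \ep_j=r^{j(k-3/2)}\ep,$$
with $|\xi_j|+\|W_j-\rho\|\le C\ep$. The $W_j$ converge at a geometric rate to
a polynomial $W_\infty$ which is homogeneous of weight two, and
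$E[W_\infty]=f(0)$.

Let $V_j=r^{2j}W_j\circ\Lambda_j^{-1}$. The polynomial
$r^{-2i}(V_{i+1}-V_i)\circ\Lambda_i$ has weighted degree at most $k$ and norm
at most $C\ep_i$. Therefore, for $|z|<r^{2j}/2$ and $i\ge j$,
$$|u-U_{V_j}|\le r^{jk},\qquad
|V_{i+1}-V_i|\le Cr^{2i}\ep_ir^{k(j-i)}\le Cr^{jk}r^{i/2}.$$
So the $V_j$ converge to a polynomial $V$ with $\|V\|\le C$, and
$|u-U_V|\le C|z|^{k/2}$.

{\it Step 2: expansions of all orders.} Now let $u$ be as in the theorem and
let $x\in D_{1/8}$ be a free boundary point. By Lemma \ref{trap},
$|\rho(x)|\le C\ep_*$. So Step 1 with $k=3$ applies to
$4^{2\gamma}u\circ H_x\circ\lambda_{1/4}$ if $\ep_*$ is small. The resulting
$W_\infty$ is close to $\rho$. Hence $W_\infty\circ\Xi=\rho$ for a map
$\Xi(z)=(Az',az_n+p(z'))$ close to the identity, with $p$ a holomorphic
quadratic form. Its Jacobian is constant, and
$|\operatorname{Jac}\Xi|^2f(x)=f_0$.

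Compose the $j$-th rescaled solution with $\Xi$ and rescale by $\lambda_{1/2}$.
As $j\to\infty$ these functions tend to $U_\rho$ uniformly, and their densities
tend to $f_0$ in every $\mathcal C^k$, uniformly in $x$. So for any $k$ we can
start Step 1 from an index $j$ which depends only on $k$ and
$\|f\|_{\mathcal C^k}$. Return to the original coordinates and note that
$\gamma\le3/2$. We get polynomials $V_{x,k}$, with degrees and coefficients
bounded uniformly in $x$, such that
\begin{equation}\label{expansion}
|w-(V_{x,k})_+|\le C_k|z-x|^{k/3}.
\end{equation}
Here and below constants may depend on the norms of $f$.

{\it Step 3: derivatives.} Let $z=x+(0,t)$ with $0<t\le1/32$. In one of the
rescalings of the iteration with $k=3$ this point becomes $(0,s)$, with
$r^2/2\le s\le1/2$. Apply there Theorem \ref{known}(c) and (b). For small
$\ep_*$ we obtain, on $B(z,ct)$,
$$w\ge ct,\qquad \pa w/\pa x_n\ge1/2,\qquad |D^lw|\le C_lt^{1-l}.$$
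Take $k=6l$ in \eqref{expansion}. For small $t$ we get
$|w-V_{x,k}|\le Ct^{2l}$ and $|D^{2l}(w-V_{x,k})|\le Ct^{-2l}$ on this ball. By
interpolation $|D^lw(z)|\le C_l$.

By Lemma \ref{trap} and the positivity of $w(x+(0,t))$, each line through
$D_{1/16}$ in the $x_n$ direction meets the free boundary exactly once in
$D_{1/8}$. Moreover $u$ vanishes below this point and is positive above it. So
our estimates hold in all of $D_{1/16}\cap\{u>0\}$. The level sets $\{w=t\}$
are graphs with uniformly bounded derivatives of each order. Hence their limit,
the free boundary, is smooth, and $w$ extends smoothly across it with positive
$x_n$-derivative.
\end{proof}

\section{Regular points}

We return to the solution of \eqref{P}. First we need a gradient estimate of
Cheng-Yau type.

\begin{lemma}\label{CY}
On $\{0<u\le t_0\}$ we have $|\pa u_e|_g^2\le Cw^{1/n-1}$.
\end{lemma}

\begin{proof}
Let $H=|\pa u_e|_g^2$, and let $Y$ be the sum of the squared $g$-norms of the
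$(2,0)$ and $(1,1)$ covariant Hessians of $u_e$. Since $Lu_e=G_e$, Bochner's
formula gives $LH\ge Y-CTH-C$. Also $|\pa H|_g^2\le2HY$. Let
$\eta=\eta_0(u/t)$, where $\eta_0\in\mathcal C_c^\infty(1/2,2)$ and
$\eta_0(1)=1$. By \eqref{est}, $|\pa\eta|_g^2+|L\eta|+T\le C/t$ on
$\{t/2\le u\le2t\}$. There, for a large constant $A$,
$$L(t\eta^2H+Au_e^2)\ge H-C .$$
So at a maximum of this function on $\{t/2\le u\le2t\}$ either $\eta=0$ or
$H\le C$. As $u_e^2\le Ct^{2/(n+1)}$, we get $tH\le Ct^{2/(n+1)}$ on $\{u=t\}$.
This is the claim.
\end{proof}

Fix $x_0\in\Gamma\setminus\Sigma$, and number the coordinates so that
$\limsup_{M\ni z\to x_0}|w_n|>0$. Constants may now depend on $x_0$. Put
$$Q=|u_n|^{n-1}u_{n\bar n}/f,\qquad q=\log Q .$$
This is the function $q$ of Lemma \ref{key} for $k=n-1$. By \eqref{keyineq} and
\eqref{est},
\begin{equation}\label{qeq}
Lq+\frac{2\re(q_n\ell_{\bar n})}{u_{n\bar n}}\ \ge\
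(n-1)\frac{|\vartheta_n|^2}{u_{n\bar n}}-\frac C{|u_n|}.
\end{equation}
For a function with constant density the last term is absent. By
\eqref{basic}, \eqref{est} and Lemma \ref{CY} we have, near $x_0$,
$$c|w_n|^{n+1}\le Q\le C|w_n|^{n-1}.$$
Therefore $Q_0=e^{q_0}:=\limsup_{M\ni z\to x_0}Q$ is positive and finite, and
there is $c_1>0$ such that $|w_n|\ge c_1$ wherever $Q\ge Q_0/2$ near $x_0$.
Call a sequence $p_j\in M$ {\it extremal} if $p_j\to x_0$ and $Q(p_j)\to Q_0$.

A {\it chart} at $p\in M$ is a map
$$\Phi(\zeta,\tau)=p+\big(\sqrt h\,\zeta,\ h(\tau+\psi(\zeta))\big),\qquad
h=w(p),$$
defined on the cylinder $Z=\{\zeta\in\CC^{n-1}\,|\ |\zeta|<r\}\times\CC$, where
$\psi$ is holomorphic and $\psi(0)=0$. Put $\tilde w=w\circ\Phi/h$ and
$\tilde u=U_{\tilde w}$. Then $\tilde u$ has density $f\circ\Phi$, we have
$\tilde w_\tau=w_n\circ\Phi$, and the function $Q$ formed from $\tilde u$ is
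$Q\circ\Phi$. The function $\psi$ is needed because the holomorphic Hessian of
$\tilde u$ in the variables $\zeta$ is not under control.

\begin{lemma}\label{chart}
There are $r,C>0$ such that every $p\in M$ close to $x_0$ with
$|w_n(p)|\ge c_1$ has a chart with $|h\psi|\le Ch^{1/6}$ and
$$\tfrac12\le\tilde w\le2,\qquad|\tilde w_\tau|\ge c_1/2,\qquad
C^{-1}I\le(\tilde u_{i\bar j})\le CI\qquad\text{on }
\Pi=\{|\zeta|<r,\ |\tau|<r\}.$$
\end{lemma}

\begin{proof}
Start with $\psi=0$. Let $\tilde g=(\tilde u_{i\bar j})$ and
$O=\{1/2<\tilde w<2,\ |\tilde w_\tau|>c_1/2\}$. After rescaling, \eqref{est}
and Lemma \ref{CY} say that the forms $d\zeta_a$, $d\tilde u$ and
$d\tilde u_\tau$ have bounded $\tilde g$-norms on $O$. In particular, curves
starting from the origin whose $\tilde g$-length is less than a fixed constant
stay in a compact subset of $O$. Let
$$\omega=\pa\tilde u/\tilde u_\tau=d\tau+\sum A_a\,d\zeta_a .$$
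The coframe $(d\zeta,\omega)$ is $\tilde g$-bounded and its exterior product
has squared norm $1/(f\circ\Phi)$. So $\tilde g$ is uniformly equivalent to
$|d\zeta|^2+|\omega|^2$ on $O$. Moreover
$d\omega=(d\pa\tilde u-d\tilde u_\tau\wedge\omega)/\tilde u_\tau$ is
$\tilde g$-bounded. Evaluating it on $\pa_\tau$ or $\pa_{\bar\tau}$ and
$\pa_{\zeta_a}-A_a\pa_\tau$ we get
\begin{equation}\label{vertical}
|\pa_\tau A_a|+|\pa_{\bar\tau}A_a|\le C\qquad\text{on }O.
\end{equation}

Lift the rays of a small ball $\{|\zeta|\le r_1\}$ to curves from the origin on
which $\omega$ vanishes. This defines a smooth section
$s(\zeta)=(\zeta,\sigma(\zeta))$ with values in $O$. The form $s^*\omega$
vanishes on radial vectors, so the homotopy formula gives
$$(s^*\omega)_\zeta(\xi)=\int_0^1t\,(s^*d\omega)_{t\zeta}(\zeta,\xi)\,dt .$$
Hence $\sup|s^*\omega|\le Cr_1(1+\sup|s^*\omega|)$. For small $r_1$ it follows
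that $|s^*\omega|\le1$ and $|s^*d\omega|\le C$.

The $(0,1)$-part of $s^*\omega$ is $\bar\pa\sigma$. By the sup-norm estimate
for $\bar\pa$ in a ball \cite{Ra86} there is $\chi$ with
$\bar\pa\chi=\bar\pa\sigma$, $\chi(0)=0$ and $|\chi|\le Cr_1$. Use the chart
given by $\psi=\sigma-\chi$. In it the section reads $\tau=\chi(\zeta)$, and
the new coefficients $A_a$ still satisfy \eqref{vertical}.

Consider the form $\alpha=\sum(A_a\circ s)\,d\zeta_a=s^*\omega-d\chi$. It is
bounded as a distribution, and $d\alpha$ is bounded. So each function
$A_a\circ s$ has bounded $\bar\pa$, and is the sum of a bounded function and a
holomorphic one. By the mean value property the latter is bounded on
$\{|\zeta|<r_1/2\}$. For small $r_1$ the vertical discs of a fixed radius
centered on the section lie in $O$ and cover $\Pi$, where $r=r_1/2$. By
\eqref{vertical} the $A_a$ are bounded on $\Pi$. So $\tilde g$ is uniformly
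equivalent to the Euclidean metric there.

Finally, any point of $\Phi(\Pi)$ is joined to $p$ within $\Phi(\Pi)$ by a
curve of $g$-length at most $Ch^{\gamma/2}$. There $g\ge ch^{2\gamma/3}I$ by
\eqref{est}. So the Euclidean diameter of $\Phi(\Pi)$ is at most
$Ch^{\gamma/6}$, which bounds $h\psi$.
\end{proof}

\begin{proposition}\label{blowup}
Let $p_j$ be an extremal sequence, with charts $\Phi_j$ as in Lemma
\ref{chart}. After passing to a subsequence there is a smooth function
$W=\re(a(\zeta)\tau)+b(\zeta)$ on $Z$, with $a\ne0$ and $b(0)=1$, such that
\begin{enumerate}
\item $\tilde w_j\to W$ in $\mathcal C^2_{loc}(\{W>0\})$, and $U_W$ is strictly
plurisubharmonic there;
\item each $y\in\{W=0\}$ has a neighborhood in which $\tilde w_j\to W_+$
uniformly and, for large $j$, all free boundary points of $\tilde u_j$ are
regular, while $|\pa_\tau\tilde w_j|\ge c$ and
$|D\tilde w_j|+|D^2\tilde w_j|\le C$ on $\{\tilde w_j>0\}$.
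\end{enumerate}
\end{proposition}

\begin{proof}
{\it Step 1: rigidity.} The holomorphic maps $\Phi_j$ tend to the constant
$x_0$ locally uniformly on $Z$. So the densities tend smoothly to $f(x_0)$. By
Theorem \ref{known}(b) we may assume that $\tilde u_j\to u_\infty$ smoothly in
$\Pi$. The function $q$ of $u_\infty$ attains its maximum $q_0$ at the origin.
By \eqref{qeq} and the strong maximum principle, $q\equiv q_0$ and
$\vartheta_\tau\equiv0$. Thus for fixed $\zeta$ the function $u_\infty$ depends
only on $t=\re(e^{i\vartheta(\zeta)}\tau)$, and
$(\pa_tu_\infty)^{n-1}\pa_t^2u_\infty=2^{n+1}Q_0f(x_0)$. Integrating, we get
\begin{equation}\label{oneD}
u_\infty=U_W+e(\zeta),\qquad W=\re(a(\zeta)\tau)+b(\zeta)>0\qquad\text{in }\Pi,
\end{equation}
where $a,b,e$ are smooth and $|a|^{n+1}=n2^{n+1}Q_0f(x_0)$.

{\it Step 2: propagation along the fibers.} Let $\zeta_j\to\zeta$ with
$|\zeta|<r$, and let $H$ be the half-plane $\{W(\zeta,\cdot)>0\}$. Let $H'$ be
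the set of points of $H$ near which $U_W(\zeta,\cdot)+e(\zeta)$ is positive and
is the smooth limit of $\tilde u_j(\zeta_j,\cdot)$. It is open and contains
$0$. On $H'$ put $w_\infty=\lim\tilde w_j(\zeta_j,\cdot)$.

For $\tau\in H'$ the sequence $\Phi_j(\zeta_j,\tau)$ is again extremal. So
$c_1\le|\pa_\tau w_\infty|\le C$. Since
$w_\infty^{1/n}|\pa_\tau w_\infty|=W^{1/n}|a|/2$, we get
\begin{equation}\label{compare}
cW\le w_\infty\le CW\qquad\text{on }H'.
\end{equation}
Apply Step 1 to the new extremal sequence and restrict to the central fiber of
its charts, where $\psi$ vanishes. It follows that on the disc with center
$\tau$ and radius $rw_\infty(\tau)$ the functions $\tilde u_j(\zeta_j,\cdot)$
form a precompact family in $\mathcal C^\infty_{loc}$. Each limit is positive
and has the form $U_{W'}+\text{const}$, with $W'$ affine and positive on the
disc. Near the center it agrees with $U_W+e$, so $W'=W(\zeta,\cdot)$ and the
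whole disc lies in $H'$.

Together with \eqref{compare} this gives $H'=H$. Letting $W\to0$ in
\eqref{compare} we find $e(\zeta)=0$. As $\zeta_j$ was arbitrary,
$\tilde w_j\to W$ locally uniformly on $\{W>0\}$, and $U_W$ is plurisubharmonic
there. The function $E[W]$ is a polynomial in $\tau,\bar\tau$, so it equals
$f(x_0)$ on all of $Z$. Theorem \ref{known}(c) now gives (1).

{\it Step 3: the boundary.} Let $W(y)=0$. By \eqref{E} the Levi form of $W$ at
$y$ is nonnegative and has nonzero determinant. Hence there is an automorphism
$\Xi(z)=y+(Az',\alpha z_n+p(z'))$, with $p$ a holomorphic polynomial and
$p(0)=0$, such that $W\circ\Xi-\rho$ has no terms of weight at most two.
Evaluating $E$ at the origin gives $|\operatorname{Jac}\Xi|^2f(x_0)=f_0$.

For a small fixed $t$ the function $W^t=t^{-2}W\circ\Xi\circ\lambda_t$ is as
close to $\rho$ on $\overline{D_2}$ as we wish. Let $u_j^t$ be the
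corresponding rescalings of $\tilde u_j$. For fixed $|z_n|\le1$ and $0<\eta<1$
the set $\{|z'|<2,\ W^t<\eta\}$ has its boundary in $\{W^t=\eta\}$. Apply the
maximum principle on these slices and let $\eta\to0$. We conclude that
$u^t_j\to U_{W^t}$ uniformly in $D_1$. So Theorem \ref{C} applies to $u_j^t$
for large $j$, and it gives (2).
\end{proof}

The proposition gives regular pieces of $\Gamma$ arbitrarily close to $x_0$,
but they might be too small to contain $x_0$. To finish, we move the extremal
sequence to a much larger height.

\begin{proof}[Proof of Theorem \ref{B}(1) and (2)]
Take an extremal sequence $p_j$ and put $s_j=|p_j-x_0|^{1/2}$, so that
$w(p_j)\le Cs_j^2$. Let
$$\ep_j=s_j+|q(p_j)-q_0|+\sup_{M\cap B(x_0,s_j^{1/7})}(q-q_0),\qquad
\eta_j=1/|\log\ep_j| .$$
Both sequences tend to zero. Starting from $p_j$, follow the curve
$z'=\text{const}$, $\dot z_n=1/(2w_n)$, along which $\dot w=1$. Stop at the
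first point $p_j^*$ where $w=s_j$ or $q=q_0-\eta_j$. Until then the speed is at
most $1/(2c_1)$. So $|p_j^*-x_0|\le Cs_j$, and the sequence $p_j^*$ is
extremal.

Apply Proposition \ref{blowup} to $p_j^*$, and let $h_j=w(p_j^*)\leq s_j$ and
$y=(0,-1/a(0))$. Then $W(y)=0$. By part (1) of the proposition and the bound on
the speed, our curves, read in the charts, approach the segment $[0,y]$. So we
may assume that $y_j=\Phi_j^{-1}(p_j)$ converges to a point of this segment.
The limit is $y$ if $w(p_j)/h_j\to0$.

{\it Claim: $h_j=s_j$ for large $j$.} Otherwise $q(p_j^*)=q_0-\eta_j$ along a
subsequence. On $\{\tilde w_j>0\}$ put
$$v_j=q_0+\ep_j-q\circ\Phi_j,\qquad
\mathcal M_jv=\tilde w_j^{1/n}\Big(\tilde Lv+
\frac{2\re(v_\tau\tilde\ell_{\bar\tau})}{\pa_\tau\pa_{\bar\tau}\tilde u_j}\Big),$$
where $\tilde L$ and $\tilde\ell$ are formed from $\tilde u_j$. The charts map
any compact subset of $Z$ into $B(x_0,Cs_j^{1/6})$, so $v_j\ge0$ there for
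large $j$. Rescaling \eqref{qeq} we get
$$\mathcal M_jv_j\le Ch_j/|\pa_\tau\tilde w_j|\le C\ep_j$$
on compact subsets of $\{W>0\}$ and near $y$.

We have $v_j(0)\ge\eta_j$, and $|\nabla v_j|\le C$ near the origin. So
$v_j\ge\eta_j/2$ on a ball of radius $c\eta_j$. The weak Harnack inequality
along chains of balls gives $v_j\ge c\eta_j^N-C\ep_j$ on each compact subset of
the connected set $\{W>0\}$, with constants depending on that subset. Hence
\begin{equation}\label{harnack}
v_j/\ep_j\to\infty\quad\text{locally uniformly in }\{W>0\}.
\end{equation}

Next we work near $y$ and write $w$ for $\tilde w_j$. The matrix
$\mathcal A=(w_{i\bar k}+w_iw_{\bar k}/(nw))$ has determinant
$(f\circ\Phi_j)/w$, and its cofactors are $O(1/w)$. So its inverse, which is
the principal part of $\mathcal M_j$, is bounded. By \eqref{E},
$$\mathcal A^{i\bar k}w_iw_{\bar k}=nw+O(w^2),\qquad
\mathcal A^{i\bar k}w_{i\bar k}=n-1+O(w).$$
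The first order part of $\mathcal M_jv$ is
$2\re\big((1/w_\tau+O(w))v_\tau\big)$. Therefore, with $z=(\zeta,\tau)$,
$$\mathcal M_jw=n+1+O(w),\qquad \mathcal M_j\log w=\frac{1+O(w)}w,\qquad
\big|\mathcal M_j|z-y|^2\big|\le C .$$
Choose $R$ small, $A$ large and then $t\leq R^2/(2A)$ small. The function
$B_j=R^2/2-|z-y|^2+Aw$ satisfies $\mathcal M_jB_j\ge1$ on
$\{|z-y|<R,\ 0<w<t\}$, and it is nonpositive on the lateral boundary
$|z-y|=R$. Fix a large $\Lambda$, and for $\delta>0$ consider
$$v_j-\Lambda\ep_jB_j-\delta\log w$$
on this set. It is a strict supersolution and it tends to $+\infty$ at the free
boundary. By \eqref{harnack} it is nonnegative on the rest of the boundary once
$j$ is large, independently of $\delta$. Letting $\delta\to0$ we get
$v_j\ge\Lambda\ep_jB_j$.

Since $\Lambda$ is arbitrary, this and \eqref{harnack} show that
$v_j(y_j)/\ep_j\to\infty$, wherever on $[0,y]$ the limit of $y_j$ lies. But
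$v_j(y_j)\le2\ep_j$. This proves the claim.

By the claim $y_j\to y$ and $|p_j-x_0|=h_j^2$. Cauchy's estimate gives
$|\nabla\psi_j|\le C/h_j$ near the origin, whence
$|\Phi_j^{-1}(x_0)-y_j|\le Ch_j^{1/2}$. So $\Phi_j^{-1}(x_0)\to y$, and $x_0$
is regular by Proposition \ref{blowup}(2).

On vectors $\xi$ with $\pa w(\xi)=0$, inequality \eqref{levi} reads
$w_{i\bar j}\xi_i\bar\xi_j\ge c|\nabla w||\xi|^2$. This passes to the limit at
regular points, which completes the proof of (1).

Regular points form a relatively open subset of $\Gamma$ disjoint from
$\Sigma$. So $\Sigma$ is compact, by (1). By compactness $\nabla w(z)\to0$
uniformly as $\operatorname{dist}(z,\Sigma)\to0$ with $z\in M$. Thus
$\sup_{\Sigma_r}w=o(r)$, and Proposition \ref{measure} gives (2).
\end{proof}

\section{Consequences and examples}

The first consequence is a gap in the possible sizes of the minimum set.

\begin{corollary}\label{gap}
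Let $u$ solve \eqref{P}. If $K$ has empty interior, then $u$ is smooth and $K$
lies locally in a totally real $\mathcal C^1$ submanifold, so
$\dim_{\HH}K\le n$. Otherwise $0<\HH^{2n-1}(\Gamma)<\infty$, and
$u\notin\mathcal C^{1,\alpha}_{loc}(\Omega)$ for every $\alpha>1/n$.
\end{corollary}

\begin{proof}
In the first case $K=\Gamma$ is Lebesgue null. So $\det(u_{i\bar j})=f$ in
$\Omega$, and \cite{CKNS85,HW73} apply. In the second case $\Gamma$ separates
$\Omega$, so $\HH^{2n-1}(\Gamma)>0$. By Theorem \ref{B} there is a regular
point, and there $u$ grows exactly like the distance to the power $1+1/n$.
\end{proof}

The criterion in Theorem \ref{B}(1) can also be used to exclude singular points
altogether.

\begin{corollary}
Let $f\equiv1$, and let $\Omega$ be strictly star-shaped with respect to the
origin, in the sense that the radial field $\mathcal R$ points strictly
outwards on $\pa\Omega$. If $\varphi$ is a sufficiently small constant, then
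$\Gamma$ is a smooth compact strictly pseudoconvex hypersurface.
\end{corollary}

\begin{proof}
Let $d=\operatorname{dist}(\cdot,\pa\Omega)$. By \eqref{nondeg}, $u=0$ where
$d\ge\sqrt\varphi$. In the remaining collar $u$ lies below the superharmonic
function $\varphi-(\sqrt\varphi\,d+d^2)/2$. So its normal derivative on
$\pa\Omega$ is at least $\sqrt\varphi/2$. Hence $h=\mathcal Ru-2u$ is positive
on $\pa\Omega$. It vanishes on $\Gamma$, and $Lh=0$ by scaling. Every component
of $M$ reaches $\pa\Omega$, so $h>0$ in $M$.

By Lemma \ref{modica}, $Lu^a\ge au^{a-1}((n+1)a-1-Cu^{1/3})$ for $0<a<1$. So
$u^{1/(n+1)}(1+u^{1/4})$ is $L$-subharmonic where $u$ is small. By the maximum
principle $u^{1/(n+1)}\le Ch\le C|\nabla u|$ there. Thus $|\nabla w|\ge c$ near
$\Gamma$, and $\Sigma=\emptyset$.
\end{proof}

\begin{example}\label{torus}
The function $u=\sum(\log|z_j|)^2$ solves \eqref{P} in $\Omega=\{u<1\}$, with
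$f=\prod(2|z_j|^2)^{-1}$. Here $\Sigma=\Gamma$ is a real $n$-dimensional torus.
\end{example}

\begin{example}\label{local}
The Pogorelov type function $|z_1|^{2/n}(1+|z_2|^2+\dots+|z_n|^2)$ from
\cite{DD16} is nonnegative and satisfies
$\det(u_{i\bar j})=n^{-2}\chi_{\{u>0\}}$. It is not $\mathcal C^1$, and its
free boundary is a complex hyperplane. So the assumptions on the boundary data
in Theorems \ref{A} and \ref{B} cannot simply be dropped.
\end{example}

\begin{remark}
We have not determined the largest possible dimension of $\Sigma$. The
Harvey-Wells theorem and Example \ref{torus} suggest that it may be $n$. We
also do not know whether $K$ has zero density at every point of $\Sigma$, as it
does at singular points of the classical obstacle problem.
\end{remark}

\end{document}
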